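\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Rinv}{\mathcal R^{\textup{inv}}}
\newcommand{\Gr}{\textup{Gr}}
\newcommand{\Skew}{\textup{Skew}}
\newcommand{\ind}{\textup{Ind}}
\newcommand{\ch}{\textup{ch}}
\newcommand{\MT}{\textup{MTSpin}}

\begin{document}

\title[Relative Index on Surfaces and the Theta-Null Divisor]{Relative Index Theory on Surfaces and the Stable Homology of the Complement of the Theta-Null Divisor}
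\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the relative index in $KO$-theory is the only obstruction to removing the harmonic spinors from an $m$-parameter family of spin surfaces, once a number of handles depending only on $m$ has been added. It follows that, in the limit of large genus, the index difference identifies the space of metrics with invertible Dirac operator with $U/Sp$. We also obtain a Madsen--Weiss theorem for the complement of the theta-null divisor in the moduli space of even spin curves. Its stable rational cohomology is the polynomial ring on the even kappa classes.
\end{abstract}

\maketitle

\section*{Introduction}

In this article we determine the secondary index theory of the Dirac operator on closed surfaces in the limit of large genus. All surfaces are spin. Unless we say otherwise, the spin structure is even, that is, bounding.

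We start with the origin of the question. On an odd dimensional manifold, a path of Dirac operators with invertible ends has a spectral flow, which Atiyah, Patodi and Singer \cite{APS} express through eta invariants and a transgression form. Xie \cite{Xie}, building on Dai and Zhang \cite{DZ}, gave a counterpart of this formula in even dimensions, where the relevant $K$-theory is odd, and evaluated relative index pairings in the manner of \cite{LMP}. Such theorems compute secondary invariants. They do not say which values these invariants take, or whether their vanishing allows a deformation through invertible operators. We ask these two questions for deformations of the metric.

Let $\Sigma_g$ be a closed surface of genus $g\geq 2$, and let $\Rinv(\Sigma_g)$ be the space of metrics on it with invertible Dirac operator. A sphere in this space bounds a disc of arbitrary metrics. The relative index of that disc is Hitchin's index difference \cite{Hit}
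\begin{equation}\label{eq:inddiff}
\pi_k\Rinv(\Sigma_g)\longrightarrow KO_{k+3}=\pi_k(U/Sp).
\end{equation}
In dimensions at least six, the index difference is known to be highly nontrivial \cite{BERW,CSS}. In dimensions at least three, the homotopy type of $\Rinv$ is a bordism invariant \cite{GP}. Surfaces behave differently, since for $g\leq 2$ every metric has invertible Dirac operator \cite{Hit}. Ammann and Dahl \cite{AD} showed that $\Rinv(\Sigma_g)$ is connected, and Lockman \cite{Loc} recently proved that \eqref{eq:inddiff} is nonzero for $k=1$ and $g\geq 3$.

The question has an algebraic form. A spin structure on a Riemann surface $C$ is a square root $L$ of the canonical bundle, and the Dirac operator is invertible exactly when $H^0(C,L)=0$. Let $\M_g$ be the moduli space of even spin curves with a marked tangent vector. Let $\M_g^\circ\subset\M_g$ be the locus where $H^0(C,L)=0$. Its complement is the \emph{theta-null divisor}, where the corresponding theta constant vanishes. A family $f\colon(X,Y)\to(\M_g,\M_g^\circ)$ has a relative index $\ind(f)\in KO^{-2}(X,Y)$. Attaching a torus along a thin neck gives a family $sf$ of genus $g+1$ with the same index, which we call the stabilization of $f$. Our main result (Theorem \ref{thm:main} below) is the following.

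\begin{theorem*}[\textbf{I}]
Let $(X,Y)$ be a finite simplicial pair of dimension at most $m$, where $m\geq1$, and put $N=4m^2(m+2)^2$. For any $g\geq2$ and any $f\colon(X,Y)\to(\M_g,\M_g^\circ)$, the family $s^Nf$ is homotopic, as a map of pairs, to a family without harmonic spinors if and only if $\ind(f)=0$.
\end{theorem*}

Note that $N$ depends neither on $g$ nor on $f$. Together with an explicit construction of families with prescribed index, this settles both questions in the limit (Theorem \ref{thm:diff} below).

\begin{theorem*}[\textbf{II}]
Let $k\geq1$. The index difference \eqref{eq:inddiff} is surjective if $g\geq n^2-n+1$ for some even $n\geq k/2$. For every $g\geq 2$, its kernel is killed by $4(k+1)^2(k+3)^2$ stabilizations. Consequently
\[
\operatorname*{hocolim}_{g\to\infty}\ \Rinv(\Sigma_g)\simeq U/Sp .
\]
\end{theorem*}

For instance, $\pi_1\Rinv(\Sigma_g)\to\Z$ is onto for all $g\geq3$, and this bound on $g$ is sharp.

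The stable homology of the moduli space of curves was computed by Madsen and Weiss \cite{MW}, and that of $\M_g$ by Galatius \cite{Gal}. We obtain the corresponding result for the complement of the theta-null divisor (Theorem \ref{thm:homology} below). Write $\M_\infty^\circ$ for the homotopy colimit of the spaces $\M_g^\circ$, and $\kappa_i\in H^{2i}$ for the Miller--Morita--Mumford classes.

\begin{theorem*}[\textbf{III}]
The space $\M^\circ_\infty$ has the integral homology of the homotopy fiber of the index map $\Omega_0^\infty\MT(2)\to SO/U$. In particular,
\[
H^*(\M^\circ_\infty;\Q)=\Q[\kappa_2,\kappa_4,\kappa_6,\dots].
\]
\end{theorem*}

So in the limit, removing the divisor kills the odd kappa classes and has no other effect on rational cohomology. We do not prove homological stability for $\M_g^\circ$. In particular, we do not know whether \eqref{eq:inddiff} is injective for a fixed large $g$.

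The proof rests on one construction. A torus with its odd spin structure carries a single holomorphic spinor up to scale. Joining $n$ such tori by thin necks along a doubled complete graph gives a surface whose Dirac operator models an arbitrary skew-symmetric $n\times n$ matrix. Attached to a given surface at finitely many points, it changes the Dirac operator by a correction that we can prescribe. When the index vanishes, we choose the matrix so that the result is invertible, and we bound its size by general position.

Several ingredients are borrowed. The description of $H^0(C,L)$ as an intersection of isotropic subspaces is due to Mumford \cite{Mum}. The plumbing of spin curves is classical \cite{Fay,Cor}. Complete graphs were used by Colin de Verdi\`ere \cite{CdV} to prescribe eigenvalues of the Laplacian. The matrices in Section \ref{sec:gen} are a linear, orthogonal version of Chaperon's generating families \cite{Cha}.

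Section \ref{sec:index} sets up the relative index, and Section \ref{sec:plumb} studies thin necks. Section \ref{sec:gen} contains the linear algebra. Theorems I, II and III are proved in Sections \ref{sec:main}, \ref{sec:diff} and \ref{sec:hom}. A known codimension estimate is recalled in the appendix.

\section{The Relative Index of a Family of Spin Surfaces}\label{sec:index}

A spin surface is a compact Riemann surface $C$ with a line bundle $L$ and an isomorphism $L^2\cong K_C$. By a harmonic spinor we mean an element of $H^0(C,L)$. The parity of $h^0=\dim H^0(C,L)$ is a deformation invariant \cite{Ati,Mum}.

For $g\geq2$, let $\M_g$ be the moduli space of quadruples $(C,L,x,v)$, where $C$ is connected of genus $g$, $L$ is even, $x\in C$ and $0\neq v\in L_x$. We call $x$ the base point. These objects have no automorphisms, so $\M_g$ is a smooth connected complex variety with a universal family. It is a classifying space for the spin mapping class group of a surface with one boundary circle. The open subset $\M_g^\circ=\{h^0=0\}$ is the complement of a proper subvariety.

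A \emph{chart} at a point of $C$ is a holomorphic coordinate $z$ centered there and defined near the closed disc $|z|\leq1$, together with a local section $\sqrt{dz}$ of $L$. A compact family in $\M_g$ has a continuous family of \emph{base charts} at $x$, defined on $|z|\leq 2$, for which $\sqrt{dz}$ at $x$ is a positive multiple of $v$. One can take a rescaled uniformizing coordinate, and the choice is unique up to homotopy.

Equip $\C^d\oplus\C^d$ with the quadratic form $q(a,b)=\sum a_jb_j$, and put $\ell_\infty=0\oplus\C^d$. Let $\Gr_d\cong SO(2d)/U(d)$ be the space of $d$-dimensional isotropic subspaces $\ell$ for which $\dim(\ell\cap\ell_\infty)$ is even. Let $\Gr_d^\circ$ be the subset where $\ell\cap\ell_\infty=0$. It consists of the graphs of skew-symmetric matrices, so it is contractible. The inclusion
\[
\Gr_d\to\Gr_{d+1},\qquad \ell\mapsto\ell\oplus(\C\oplus0),
\]
is $(2d-1)$-connected. The union $\Gr_\infty=SO/U$ is the identity component of the space $O/U$ which represents $KO^{-2}$. It is simply connected, and $\pi_{k+1}(\Gr_\infty)=KO_{k+3}$ for $k\geq1$.

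Let $p_1,\dots,p_d$ be distinct points of $C$ with charts, and let $D=\sum p_j$. A section $\varphi\in H^0(C,L(D))$ has expansions
\[
\varphi=\big(a_j(\varphi)z^{-1}+b_j(\varphi)+O(z)\big)\sqrt{dz}\qquad\text{at }p_j.
\]
We say that the points form a \emph{separating system} if $H^0(C,L(-D))=0$. In that case $\varphi\mapsto(a(\varphi),b(\varphi))$ is injective. Its image $\ell(C)$ has dimension $d$ by the Riemann--Roch theorem, and is isotropic by the residue theorem applied to $\varphi^2$. Moreover
\begin{equation}\label{eq:mumford}
\ell(C)\cap\ell_\infty\cong H^0(C,L),
\end{equation}
cf.\ \cite{Mum}. The subspace $\ell(C)$ varies continuously in families. Since $\deg L=g-1$, any $g$ distinct points form a separating system.

\begin{definition}
Let $(X,Y)$ be a finite simplicial pair and $f\colon(X,Y)\to(\M_g,\M_g^\circ)$ a map, written $t\mapsto C_t$. Choose $g$ points on the positive real axis of the base chart, with translates of a multiple of $z$ as charts. The \emph{relative index} $\ind(f)\in KO^{-2}(X,Y)$ is the homotopy class of
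\[
(X,Y)\to(\Gr_\infty,\Gr^\circ_\infty),\qquad t\mapsto\ell(C_t).
\]
\end{definition}

\begin{lemma}\label{lem:points}
Any continuous family of separating systems which avoids the base point defines the same class $\ind(f)$.
\end{lemma}

\begin{proof}
Slide the $g$ reference points towards the base point until they are disjoint from the given system. We can then compare both systems with their union. Reordering the points has no effect, because $GL_d(\C)$ is connected. So it is enough to add one point to a separating system.

Let $\ell$ and $\ell'$ be the subspaces before and after. The part of $\ell'$ where $a_{d+1}=0$ projects isomorphically onto $\ell$. Hence $\ell'$ also contains a vector with $a_{d+1}=1$. The transformation $(a_{d+1},b_{d+1})\mapsto(\lambda a_{d+1},\lambda^{-1}b_{d+1})$ preserves $q$ and $\ell_\infty$. As $\lambda\to\infty$, it moves $\ell'$ to $\ell\oplus(\C\oplus0)$, uniformly on $X$. This is a homotopy of maps of pairs.
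\end{proof}

\begin{remark}\label{rem:analytic}
The class $\ind(f)$ is the analytic family index of the Dirac operators \cite{AS,Ati}. Indeed, that index is the class of the family of skew Fredholm forms $\int\varphi\,\bar\partial\psi$, and $\ell(C)$ is the finite dimensional reduction of this form along the functionals which average a spinor against radial bump functions at the $p_j$. We use this remark only to give our invariants their usual names.
\end{remark}

\section{Thin Necks}\label{sec:plumb}

Let $z$ and $w$ be two charts with disjoint discs on a possibly disconnected spin surface, and let $0<|\varepsilon|\leq1$. Remove the discs $|z|<|\varepsilon|^2$ and $|w|<|\varepsilon|^2$. Identify what remains of the two unit discs by
\[
zw=-\varepsilon^2,\qquad \sqrt{dw}=\frac{\varepsilon}{z}\sqrt{dz}.
\]
We call this a \emph{neck with parameter $\varepsilon$} from $z$ to $w$. Distinct necks always use disjoint discs.

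A holomorphic spinor on the neck has expansions $\sum\varphi_\nu z^\nu\sqrt{dz}=\sum\psi_\nu w^\nu\sqrt{dw}$. Comparing coefficients gives, for $\nu\geq0$,
\begin{equation}\label{eq:neck}
\varphi_{-\nu-1}=(-1)^\nu\varepsilon^{2\nu+1}\psi_\nu,\qquad
\psi_{-\nu-1}=-(-1)^{\nu}\varepsilon^{2\nu+1}\varphi_\nu .
\end{equation}
Suppose that $|\varepsilon|\leq1/2$ and that $|\psi|\leq A$ on $|w|=1$. By Cauchy's estimates, the polar part on the $z$-side is
\begin{equation}\label{eq:polar}
\sum_{\nu<0}\varphi_\nu z^\nu=\frac{\varepsilon\psi_0}{z}+O(|\varepsilon|^3A)\qquad\text{on }|z|\geq\tfrac12 .
\end{equation}
The same holds on the $w$-side, with $-\varepsilon\varphi_0$ in place of $\varepsilon\psi_0$.

If $C$ is one of the pieces being glued, let $\|\varphi\|_C$ be the supremum of $|\varphi|$ on $C$ outside the open unit discs of the necks and of the marked points. We shrink the charts at the marked points so that all these discs are disjoint. Consider a sequence of spinors with at most simple poles at the marked points, for which $\|\varphi\|_C$ is bounded and the polar parts \eqref{eq:polar} converge. The regular parts are then bounded on the unit discs. By Montel's theorem, a subsequence converges to a meromorphic spinor on $C$ with the limiting polar parts, and the norms $\|\varphi\|_C$ converge as well. This remains true if $C$ and its charts vary in a compact family.

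\begin{lemma}\label{lem:necks}
Let connected spin surfaces $C_1,\dots,C_r$ with charts vary in a compact family, and join them by finitely many necks to a connected surface $C_\varepsilon$. Suppose that $C_2,\dots,C_r$ have no harmonic spinors. Suppose also that $C_1$ has a separating system away from the necks.

When all neck parameters are small, this system is separating on $C_\varepsilon$. As they tend to zero, $\ell(C_\varepsilon)\to\ell(C_1)$ uniformly. In particular, if $C_1$ has no harmonic spinors either, then neither does $C_\varepsilon$ for all sufficiently small parameters.
\end{lemma}

\begin{proof}
Take a sequence of parameters tending to zero, and sections $\varphi\in H^0(C_\varepsilon,L(D))$ with $\max_i\|\varphi\|_{C_i}=1$. By \eqref{eq:polar}, a subsequence converges to a nonzero spinor on the disjoint union of the $C_i$, with at most simple poles at $D$. The limit vanishes on $C_2,\dots,C_r$. So $(a(\varphi),b(\varphi))$ converges to a nonzero vector of $\ell(C_1)$.

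This shows that the system separates for small parameters, and that every limit of unit vectors in $\ell(C_\varepsilon)$ lies in $\ell(C_1)$. The two spaces have the same dimension, so the convergence follows. The last statement is the case of the empty system.
\end{proof}

We can now define stabilization. Let $B$ be a connected spin surface of genus $N\geq1$ without harmonic spinors, with two disjoint charts. Given $f\colon(X,Y)\to(\M_g,\M_g^\circ)$, join the base chart of $C_t$ to the first chart of $B$ by a neck with small parameter $\varepsilon>0$. The second chart supplies the new base point. By Lemma \ref{lem:necks}, this is a map of pairs
\[
f\#B\colon(X,Y)\to(\M_{g+N},\M^\circ_{g+N}),
\]
and its homotopy class does not depend on $\varepsilon$.

The class does not depend on $B$ either. Even spin curves of genus $N$ with two marked tangent vectors form a connected complex manifold, and those with harmonic spinors form a proper analytic subset. Thus any two choices of $B$ are joined by a path, to which Lemma \ref{lem:necks} applies.

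We write $sf=f\#B$ for $N=1$. Lemma \ref{lem:necks} for three pieces gives $(f\#B)\#B'\simeq f\#(B\#B')$, so $f\#B\simeq s^Nf$ in general. Computing the index with $g$ points in the annulus $1<|z|<2$ of the old base chart, we obtain from Lemmas \ref{lem:points} and \ref{lem:necks} that
\begin{equation}\label{eq:stab}
\ind(sf)=\ind(f).
\end{equation}

We come to the basic construction. Let $n$ be even, and let $\Skew_n$ be the space of complex skew-symmetric $n\times n$ matrices. Let $E_1,\dots,E_n$ be copies of a large flat torus with the odd spin structure, so that $H^0(E_i,L)=\C\sqrt{dz}$. All charts on these tori are translates of the flat coordinate, and are fixed once and for all.

\begin{definition}
Fix $\rho>0$. Let $\Lambda\in\Skew_n$ have entries of absolute value less than $\rho$, and let $\delta>0$ be small. The surface $H_\delta(\Lambda)$ is obtained by joining $E_i$ to $E_l$, for every $i<l$, by two necks with parameters
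\[
\delta^2(\Lambda_{il}+\rho)\qquad\text{and}\qquad-\delta^2\rho .
\]
\end{definition}

Neither parameter vanishes. So $H_\delta(\Lambda)$ is a continuous family of smooth connected surfaces, of genus $n^2-n+1$. Put $\ell_\Lambda=\{(-\Lambda b,b):b\in\C^n\}\in\Gr_n$.

\begin{lemma}\label{lem:tori}
Choose one further point $y_i$ on each $E_i$. For small $\delta$, these points form a separating system on $H_\delta(\Lambda)$. As $\delta\to0$, the image of $\ell(H_\delta(\Lambda))$ under $(a,b)\mapsto(\delta^{-2}a,b)$ converges to $\ell_\Lambda$, uniformly for $\Lambda$ in compact sets. In particular, if $\Lambda$ is invertible, then $H_\delta(\Lambda)$ has no harmonic spinors for small $\delta$.
\end{lemma}

\begin{proof}
Let $\delta\to0$, and take sections $\varphi$ with at most simple poles at the $y_i$ and with $\max_i\|\varphi\|_{E_i}=1$. Apply the residue theorem on $E_i$ to the one-form $\varphi\sqrt{dz}$. By \eqref{eq:neck}, each neck contributes its parameter, up to sign, times the constant coefficient of $\varphi$ at its other end. Hence $a_i(\varphi)=O(\delta^2)$.

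A subsequence therefore converges to $u_i\sqrt{dz}$ on $E_i$, for some $0\neq u\in\C^n$. The signs in \eqref{eq:neck} are opposite at the two ends of a neck. So the residue theorem now reads
\[
a_i(\varphi)+\delta^2(\Lambda u)_i=o(\delta^2).
\]
Thus $(\delta^{-2}a(\varphi),b(\varphi))\to(-\Lambda u,u)$, and we conclude as in Lemma \ref{lem:necks}.
\end{proof}

Now let $C$ be a connected spin surface of genus $g$ with charts at $p_1,\dots,p_d$, where $1\leq d\leq n$. For $0<\theta\leq1$, let $Z_\delta(C,\Lambda,\theta)$ be obtained from $C$ and $H_\delta(\Lambda)$ by adding, for each $j\leq d$, a neck with parameter $\theta\delta$ from $p_j$ to $E_j$. Its genus is $g+d+n^2-n$.

Let $\pi\colon\C^n\to\C^d$ be the projection onto the first $d$ coordinates, and $\pi^T$ its transpose. Consider the linear system
\begin{equation}\label{eq:model}
a(\varphi)=\theta\,\pi u,\qquad \Lambda u=\theta\,\pi^Tb(\varphi),
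\end{equation}
for $\varphi\in H^0(C,L(D))$ and $u\in\C^n$. It makes sense for $\theta=0$ as well.

\begin{proposition}\label{prop:attach}
Let $C$, its charts, $\Lambda$ and $\theta\in[0,1]$ vary in a compact family for which \eqref{eq:model} has only the zero solution. Then there is $\delta_0>0$ such that $Z_\delta(C,\Lambda,\theta)$ has no harmonic spinors for all $0<\delta<\delta_0$ and all members of the family with $\theta>0$.
\end{proposition}

\begin{proof}
Suppose not. Then there are harmonic spinors $\varphi$ along a sequence with $\delta\to0$, and we may assume that the other data converge. Normalize them so that
\[
\max\big(\|\varphi\|_C,\ \delta\|\varphi\|_{E_1},\dots,\delta\|\varphi\|_{E_n}\big)=1 .
\]
On each $E_i$, the polar parts of $\delta\varphi$ are $O(\delta^2)$ by \eqref{eq:polar}. So along a subsequence $\delta\varphi\to u_i\sqrt{dz}$ on $E_i$. On $C$, the polar part at $p_j$ then converges to $\theta u_j/z$, again by \eqref{eq:polar}. So along a further subsequence $\varphi$ converges on $C$ to a section $\varphi_\infty\in H^0(C,L(D))$ with $a(\varphi_\infty)=\theta\pi u$. By the normalization, $(\varphi_\infty,u)\neq0$.

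The residues of $\varphi\sqrt{dz}$ on $E_i$ add up to zero. By \eqref{eq:neck}, the necks to the other tori contribute $\delta(\Lambda u)_i+o(\delta)$. If $i\leq d$, the neck to $C$ contributes $-\delta\theta b_i(\varphi_\infty)+o(\delta)$. Dividing by $\delta$, we see that $(\varphi_\infty,u)$ solves \eqref{eq:model}. This is a contradiction.
\end{proof}

\section{Generating Families}\label{sec:gen}

In this section we find the matrix $\Lambda$. For $\ell\in\Gr_d$ and $\Lambda\in\Skew_n$, put
\[
V(\ell,\Lambda)=\{u\in\C^n:\ \Lambda u=\pi^Tb\ \text{ for some $b$ with }(\pi u,b)\in\ell\}.
\]
For a separating system and $\theta=1$, the solution space of \eqref{eq:model} is isomorphic to $V(\ell(C),\Lambda)$. The condition $V(\ell,\Lambda)=0$ is open.

\begin{proposition}\label{prop:gen}
Let $(X,Y)$ be a finite simplicial pair of dimension at most $m$, with $Y\neq\emptyset$, and let $d\geq2$. Suppose that $\ell\colon X\to\Gr_d$ is homotopic, relative to $Y$, to a map into $\Gr_d^\circ$. Then for every even $n\geq2d+m/2$ there is a continuous map $\Lambda\colon X\to\Skew_n$ such that
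\begin{enumerate}
\item $V(\ell_t,\Lambda_t)=0$ for all $t\in X$;
\item on $Y$, the map $\Lambda$ is a constant invertible matrix $\Lambda_\infty$ with $\pi\Lambda_\infty^{-1}\pi^T=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first find $\Lambda$ for some large even $n$, and then decrease $n$.

The group $SO(q)$ acts transitively on $\Gr_d$, so the given homotopy lifts to this group, with the value $1$ on $X\times\{0\}\cup Y\times[0,1]$. Subdividing $[0,1]$, we get maps $\gamma^1,\dots,\gamma^r\colon X\to SO(q)$ which are uniformly close to $1$, equal $1$ on $Y$, and satisfy
\begin{equation}\label{eq:transverse}
(\gamma^r_t\cdots\gamma^1_t\,\ell_t)\cap\ell_\infty=0\qquad\text{for all }t\in X.
\end{equation}
Since $\gamma^j$ is close to $1$, the relation $(a',b')=\gamma^j(a,b)$ can be solved for $a'$ and $b$ in terms of $a$ and $b'$. The identity $q(a',b')=q(a,b)$ shows that it then takes the form
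\[
a'=M_ja+B_jb',\qquad b=A_ja+M_j^Tb',
\]
with $A_j$ and $B_j$ skew-symmetric. On $Y$ we have $A_j=B_j=0$ and $M_j=1$.

Write a vector of $\C^{2dr}$ as $u=(a_0,b_1,a_1,\dots,a_{r-1},b_r)$, where now each entry lies in $\C^d$, and $\pi u=a_0$. For $1\leq j\leq r$, define the components of $\Lambda u$ to be
\begin{align*}
A_ja_{j-1}+M_j^Tb_j-b_{j-1}&\qquad\text{in the position of }a_{j-1},\\
a_j-M_ja_{j-1}-B_jb_j&\qquad\text{in the position of }b_j,
\end{align*}
where the terms $b_0$ and $a_r$ are omitted. The matrix $\Lambda$ is skew-symmetric. The equation $\Lambda u=\pi^Tb$ says exactly that
\[
(a_j,b_j)=\gamma^j(a_{j-1},b_{j-1})\quad\text{for }1\leq j\leq r,\qquad\text{with }b_0=b,\ a_r=0 .
\]
If $(a_0,b)\in\ell_t$, then \eqref{eq:transverse} forces $(a_0,b)=0$, and hence $u=0$. This proves (1). On $Y$, the equation has the unique solution $a_j=0$, $b_j=b$. This proves (2).

Now suppose that (1) and (2) hold for some even $n>2d+m/2$. We show that they hold for $n-2$. After a small perturbation fixed on $Y$, we may assume that $\Lambda$ is smooth on each simplex. Regard $\Lambda_t$ as a skew bilinear form, and let $W=\ker\pi$.

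If $u$ lies in the radical of $\Lambda_t|_W$, then $\Lambda_tu=\pi^Tb$ for some $b\in\C^d$. By (1), $b=0$ implies $u=0$. So the radical has dimension at most $d$, and $\Lambda_t|_W$ has rank at least $n-2d$. Over each simplex, the union of the radicals is therefore locally contained in submanifolds of real codimension $2(n-2d)>m$. By general position, there is a map $e\colon X\to W$ which is constant on $Y$ and avoids the radicals. The condition $\Lambda_t(e_t,e'_t)=1$ defines a nonempty affine subspace of $W$ for each $t$. So there is a continuous choice of $e'_t\in W$ satisfying it, constant on $Y$.

Let $P_t$ be the plane spanned by $e_t$ and $e_t'$, and let $P_t^\perp$ be its orthogonal complement for $\Lambda_t$. Then
\[
\C^n=P_t\oplus P_t^\perp,\qquad W=P_t\oplus(P_t^\perp\cap W).
\]
The bundle $P^\perp\cap W$ is constant on $Y$, and is stably trivial relative to $Y$. Its complex rank is $n-d-2\geq n-2d>m/2$, so it is trivial relative to $Y$. Hence there is a trivialization $P_t^\perp\cong\C^{n-2}$, constant on $Y$, under which $\pi$ is the standard projection.

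Since $\pi$ vanishes on $P_t$, every solution of $\Lambda_tu=\pi^Tb$ lies in $P_t^\perp$. The solutions are the same as for the restricted form. So the restriction of $\Lambda_t$ to $P_t^\perp$ satisfies (1) and (2).

Repeating this step, we reach an even $n\leq2d+m/2$. Any larger even size is obtained by adding constant invertible $2\times2$ blocks.
\end{proof}

\section{Removing Harmonic Spinors}\label{sec:main}

To make the number of handles independent of $g$, we need a separating system of bounded size. Put $d=m(m+1)$, and fix disjoint closed discs $\Delta_1,\dots,\Delta_d$ in $\{0<|z|<1\}$. We regard them as subsets of the base chart.

\begin{lemma}\label{lem:few}
Let $\dim X\leq m$, where $m\geq1$, and let $f\colon(X,Y)\to(\M_g,\M_g^\circ)$. After a small homotopy of $f$, there is a continuous family of separating systems with $p_j(t)\in\Delta_j$ for $1\leq j\leq d$.
\end{lemma}

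\begin{proof}
By Lemma \ref{lem:codim}, the locus $\{h^0=h\}$ has real codimension at least $2(h-1)$ in $\M_g$. By general position we may assume that $h^0(C_t)\leq m/2+1$ for all $t$. Since $h^0$ is even, this gives $h^0(C_t)\leq m$.

Divide the discs into $m+1$ groups of $m$ discs each. A nonzero harmonic spinor cannot vanish on a disc. So for each $t$ and each group we can choose, one after another, a point in each disc of the group so that these $m$ points form a separating system on $C_t$. The points with the same coordinates still separate for nearby $t$.

Triangulate $X$ finely. In the second barycentric subdivision, let $X_i$ be the union of the closed stars of the barycenters of the $i$-simplices. The sets $X_0,\dots,X_m$ cover $X$, and each is a disjoint union of small closed pieces. On each piece of $X_i$, choose a constant separating system in the $i$-th group of discs. Extend each $p_j$ from $X_i$ to a map $X\to\Delta_j$ by Tietze's theorem. The resulting $d$ points separate for every $t$.
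\end{proof}

\begin{theorem}\label{thm:main}
Let $(X,Y)$ be a finite simplicial pair of dimension at most $m$, where $m\geq1$, and let $f\colon(X,Y)\to(\M_g,\M_g^\circ)$. Let $N\geq4m^2(m+2)^2$. Then $s^Nf$ is homotopic, as a map of pairs, to a map into $\M^\circ_{g+N}$ if and only if $\ind(f)=0$.
\end{theorem}

\begin{proof}
The condition is necessary by \eqref{eq:stab}. Suppose that $\ind(f)=0$. Adding an isolated vertex, we may assume that $Y\neq\emptyset$. Put
\[
d=m(m+1),\qquad n=2m(m+2),\qquad N_0=d+n^2-n\leq n^2 .
\]
Further stabilization preserves the conclusion, so it is enough to treat $N=N_0$.

Choose points $p_j(t)$ as in Lemma \ref{lem:few}, with charts $(z-z(p_j))/\tau$ for a small fixed $\tau>0$. We take $z/\tau$ as the new base chart. By Lemma \ref{lem:points}, the map $t\mapsto\ell(C_t)\in\Gr_d$ represents zero in $\Gr_\infty$. Since $m\leq2d-2$, it represents zero already in $\Gr_d$. It is therefore homotopic, relative to $Y$, to a map into $\Gr_d^\circ$. Let $\Lambda_t$ and $\Lambda_\infty$ be given by Proposition \ref{prop:gen}, and choose $\rho$ larger than the absolute values of all their entries.

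The system \eqref{eq:model} has only the zero solution in the following two cases.
\begin{enumerate}
\item[(a)] $t\in X$, $\Lambda=\Lambda_t$ and $\theta=1$.
\item[(b)] $t\in Y$, $\Lambda=\Lambda_\infty$ and $0\leq\theta\leq1$.
\end{enumerate}
Case (a) is Proposition \ref{prop:gen}(1). In case (b) we have $u=\theta\Lambda_\infty^{-1}\pi^Tb(\varphi)$, so $a(\varphi)=\theta\pi u=0$ by Proposition \ref{prop:gen}(2). Thus $\varphi$ is a harmonic spinor on $C_t$. Hence $\varphi=0$, and then $u=0$.

Fix $\delta$ so small that Proposition \ref{prop:attach} applies in both cases, and so that $H=H_\delta(\Lambda_\infty)$ has no harmonic spinors (Lemma \ref{lem:tori}). By (a), the family
\[
f_1(t)=Z_\delta(C_t,\Lambda_t,1)
\]
maps all of $X$ into $\M^\circ_{g+N_0}$. It remains to deform $f_1$ to $s^{N_0}f$ without creating harmonic spinors over $Y$.

First move $\Lambda_t$ linearly to $\Lambda_\infty$. This changes nothing over $Y$. Next decrease $\theta$ from $1$ to a small value $\theta_0>0$, to be chosen below. By (b), no harmonic spinors appear over $Y$. We have arrived at the surfaces $C_t$ joined to the fixed surface $H$ by $d$ necks with parameter $\theta_0\delta$.

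Now move $p_j(t)$ linearly to the center $\zeta_j$ of $\Delta_j$. Then contract these points, their charts and the new base chart towards $z=0$ by the map $z\mapsto\varepsilon^2z$, with $\varepsilon$ decreasing from $1$ to some $\varepsilon_0>0$. For any given $\varepsilon_0$, these data form a compact family. By Lemma \ref{lem:necks}, no harmonic spinors appear over $Y$ if $\theta_0$ is small enough in terms of $\varepsilon_0$.

To identify the final family, let $\mathbb P^1$ have the coordinate $\zeta$, and the chart $w=-1/\zeta$ at infinity. Joining $C_t$ to $\mathbb P^1$ by a neck with parameter $\varepsilon$ gives back $C_t$, with $z=\varepsilon^2\zeta$. Let $B_\theta$ be $\mathbb P^1$ joined to $H$ at the points $\zeta_j$ by necks with parameter $\theta\delta$, and equip it with the charts $w$ and $\zeta/\tau$. Then the final family is $C_t$ joined to $B_{\theta_0}$ by a neck with parameter $\varepsilon_0$.

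Apply Lemma \ref{lem:necks} to the pieces $\mathbb P^1$, $H$, and to the pieces $C_t$, $\mathbb P^1$, $H$ with $t\in Y$. It gives $\eta>0$ such that, for all $\varepsilon,\theta\in(0,\eta)$, neither $B_\theta$ nor the glued surface has harmonic spinors. Choose first $\varepsilon_0<\eta$, and then $\theta_0<\eta$ small enough for the previous step. We may now decrease $\varepsilon$ as far as we like. So the final family represents $f\#B_{\theta_0}\simeq s^{N_0}f$.
\end{proof}

\begin{corollary}
Let $f\colon X\to\M_g$ be a family over a closed oriented surface $X$. Some stabilization of $f$ is homotopic to a family without harmonic spinors if and only if $\langle f^*\kappa_1,[X]\rangle=0$, that is, if and only if the total space has signature zero.
\end{corollary}

\begin{proof}
Here $[X,SO/U]\cong H^2(X;\Z)$ is detected by $\ch_1$ of the tautological bundle. By \eqref{eq:grr} below, this class pulls back to $-\kappa_1/24$.
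\end{proof}

\section{The Index Difference}\label{sec:diff}

The space of metrics on $\Sigma_g$ fibers over Teichm\"uller space with contractible fibers \cite{EE}. So does the universal cover of $\M_g$. Invertibility of the Dirac operator depends only on the point of Teichm\"uller space. Hence $\Rinv(\Sigma_g)$ is weakly equivalent to the preimage of $\M_g^\circ$ in the contractible universal cover of $\M_g$. In other words, it is the homotopy fiber of $\M_g^\circ\to\M_g$. It is connected, being equivalent to the complement of a proper analytic subset of Teichm\"uller space. The index difference \eqref{eq:inddiff} is the homomorphism
\[
\pi_k\Rinv(\Sigma_g)\cong\pi_{k+1}(\M_g,\M_g^\circ)\xrightarrow{\ \ind\ }\pi_{k+1}(\Gr_\infty,\Gr^\circ_\infty)=KO_{k+3}.
\]

Both $\M_g$ and $\M_g^\circ$ are algebraic varieties, so the pair $(\M_g,\M_g^\circ)$ is weakly equivalent to a finite simplicial pair. We tacitly replace it by such a model. Stabilization then defines maps of pairs $s\colon(\M_g,\M_g^\circ)\to(\M_{g+1},\M^\circ_{g+1})$, and thus maps $\Rinv(\Sigma_g)\to\Rinv(\Sigma_{g+1})$. Let $(\M_\infty,\M_\infty^\circ)$ be the mapping telescope. By \eqref{eq:stab}, the index extends to a map of pairs
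\begin{equation}\label{eq:limit}
\ind\colon(\M_\infty,\M_\infty^\circ)\to(\Gr_\infty,\Gr_\infty^\circ).
\end{equation}

We need the following step of Bott periodicity \cite[\S24]{Mil}. For even $n$, let $\mathcal A_n\cong U(n)/Sp(n/2)$ be the space of unitary matrices in $\Skew_n$. For $\Lambda\in\mathcal A_n$, the subspaces $\ell_{\sigma\Lambda}$ with $0\leq\sigma\leq\infty$ trace a minimal geodesic in $\Gr_n$ from $\ell_\infty$ to $\C^n\oplus0$. The resulting map from $\mathcal A_n$ to the path space becomes, as $n\to\infty$, a weak equivalence
\[
U/Sp\to\Omega(SO/U).
\]
Moreover, $\mathcal A_n\to U/Sp$ is $2n$-connected, because $U(n)\to U$ is $2n$-connected and $Sp(n/2)\to Sp$ is $(2n+2)$-connected.

\begin{theorem}\label{thm:diff}
Let $k\geq1$.
\begin{enumerate}
\item If $n$ is even, $k\leq2n$ and $g\geq n^2-n+1$, then \eqref{eq:inddiff} is surjective.
\item For every $g\geq2$, the kernel of \eqref{eq:inddiff} maps to zero in $\pi_k\Rinv(\Sigma_{g+N})$, where $N=4(k+1)^2(k+3)^2$.
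\item The map \eqref{eq:limit} identifies $\M^\circ_\infty$ with the homotopy fiber of $\M_\infty\to SO/U$, and $\operatorname{hocolim}_g\Rinv(\Sigma_g)\simeq U/Sp$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By \eqref{eq:stab}, we may assume that $g=n^2-n+1$. Since $k\leq2n$, any class in $\pi_{k+1}(SO/U)$ is the image under Bott's map of some $\Lambda\colon S^k\to\mathcal A_n$. Extend $\Lambda$ radially to a map $D^{k+1}\to\Skew_n$. The part of each geodesic with $\sigma\geq1$ lies in $\Gr_n^\circ$. So the given class is represented by
\[
(D^{k+1},S^k)\to(\Gr_n,\Gr_n^\circ),\qquad t\mapsto\ell_{\Lambda_t}.
\]
Consider the family $t\mapsto H_\delta(\Lambda_t)$ with $\rho=2$, with a fixed base point on $E_1$. By Lemma \ref{lem:tori}, for small $\delta$ it is a map $(D^{k+1},S^k)\to(\M_g,\M_g^\circ)$. The rescaling in that lemma is homotopic to the identity through maps of $(\Gr_n,\Gr_n^\circ)$. So by Lemmas \ref{lem:points} and \ref{lem:tori}, the index of this family is the given class.

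(2) Apply Theorem \ref{thm:main} to $(X,Y)=(D^{k+1},S^k)$, with $m=k+1$.

(3) By (1) and (2), the map \eqref{eq:limit} is bijective on the relative homotopy groups $\pi_{k+1}$ for all $k\geq1$. The relative sets $\pi_1$ are trivial on both sides, and all four spaces are connected. So \eqref{eq:limit} induces a weak equivalence from the homotopy fiber of $\M_\infty^\circ\to\M_\infty$ to that of $\Gr^\circ_\infty\to\Gr_\infty$. The first of these is $\operatorname{hocolim}_g\Rinv(\Sigma_g)$, and the second is $\Omega(SO/U)\simeq U/Sp$. Since $\Gr_\infty^\circ$ is contractible, both assertions follow.
\end{proof}

\section{Stable Homology}\label{sec:hom}

Let $\MT(2)$ be the Thom spectrum of the negative of the universal plane bundle over $B\textup{Spin}(2)$. We use the spin version of the Madsen--Weiss theorem \cite{MW}, proved by Galatius \cite{Gal} on the basis of Harer's stability theorem \cite{Har}. It states that the Pontrjagin--Thom map
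\[
\alpha\colon\M_\infty\to\Omega_0^\infty\MT(2)
\]
is an isomorphism on integral homology. Here the target is one component of the infinite loop space. In particular, $H^*(\M_\infty;\Q)=\Q[\kappa_1,\kappa_2,\dots]$.

A homology equivalence induces an isomorphism on $KO^{-2}$. So there is a map
\[
\iota\colon\Omega_0^\infty\MT(2)\to SO/U,
\]
unique up to homotopy, with $\iota\circ\alpha\simeq\ind$. We call it the index map. By Remark \ref{rem:analytic} and the index theorem for families, its restriction to each $\M_g$ agrees with the class given by the $KO$-orientation of $\MT(2)$, cf.\ \cite{Ebe}.

\begin{theorem}\label{thm:homology}
The map $\alpha$ induces an integral homology equivalence from $\M_\infty^\circ$ to the homotopy fiber of $\iota$. The restriction $H^*(\M_\infty;\Q)\to H^*(\M^\circ_\infty;\Q)$ is onto, and its kernel is the ideal generated by the classes $\kappa_{2j-1}$, $j\geq1$.
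\end{theorem}

\begin{proof}
By Theorem \ref{thm:diff}(3), the space $\M_\infty^\circ$ is the pullback of the path fibration over $SO/U$ along $\iota\circ\alpha$. The homotopy fiber of $\iota$ is its pullback along $\iota$. Since $SO/U$ is simply connected, both Serre spectral sequences have untwisted coefficients. The map $\alpha$ is an isomorphism on their $E^2$-terms, which proves the first statement.

The ring $H^*(SO/U;\Q)$ is polynomial on the components $\ch_{2j-1}$, $j\geq 1$, of the Chern character of the tautological bundle. Hence $H^*(U/Sp;\Q)$ is an exterior algebra on classes $y_{4j-3}$ which transgress to them.

The tautological bundle pulls back to the bundle with fibers $H^0(C,L(D))$. Here $H^1(C,L(D))=0$, and the charts trivialize $L(D)|_D$. So up to a trivial summand it is the index bundle of $L$. The Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{eq:grr}
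\ind^*(\ch_{2j-1})=\frac{B_{2j}(1/2)}{(2j)!}\,\kappa_{2j-1},
\end{equation}
where $B_{2j}(x)$ is the Bernoulli polynomial. The coefficient is nonzero, since $B_{2j}(1/2)=(2^{1-2j}-1)B_{2j}(0)$.

The rational Serre spectral sequence of $U/Sp\to\M_\infty^\circ\to\M_\infty$ therefore starts from
\[
\Q[\kappa_1,\kappa_2,\dots]\otimes{\textstyle\bigwedge}[y_1,y_5,y_9,\dots],
\]
and $y_{4j-3}$ transgresses to a nonzero multiple of $\kappa_{2j-1}$. This is the Koszul complex of a regular sequence. It converges to $\Q[\kappa_2,\kappa_4,\dots]$, concentrated on the base.
\end{proof}

The kappa classes are pulled back from the moduli space of even spin curves without marked points. This gives a statement in finite genus.

\begin{corollary}
Fix a degree. If $g$ is large enough, the classes $\kappa_2,\kappa_4,\dots$ satisfy no polynomial relation of that degree on the complement of the theta-null divisor in the moduli space of even spin curves of genus $g$.
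\end{corollary}

\begin{proof}
The rational homology of $\M_\infty^\circ$ in the given degree is finite dimensional, and is the direct limit of that of the spaces $\M_g^\circ$. So it is the image of the homology of $\M_g^\circ$ for large $g$. Dually, restriction to $\M_g^\circ$ is injective in that degree.
\end{proof}

\appendix

\section{Curves with Many Harmonic Spinors}

The following estimate is known, and sharper results can be found in \cite{Harris,Tei}. We include the short proof.

\begin{lemma}\label{lem:codim}
For $h\geq2$, the locus $\{h^0=h\}\subset\M_g$ is locally contained in complex submanifolds of codimension $h-1$.
\end{lemma}

\begin{proof}
Let $\varphi_1,\dots,\varphi_h$ be a basis of $H^0(C,L)$. Parametrize the nearby complex structures by Beltrami differentials $\mu$ in a finite dimensional slice. The harmonic spinors for $\mu$ are the solutions of $\bar\partial\psi-\mu\,\partial\psi-\frac12(\partial\mu)\psi=0$. They form the radical of the skew Fredholm form
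\[
\omega_\mu(\varphi,\psi)=\int\varphi\,\bar\partial\psi-\frac12\int\mu\,(\varphi\,\partial\psi-\psi\,\partial\varphi)
\]
on the Sobolev space $H^{1/2}(C,L)$.

For small $\mu$, this form is nondegenerate on a fixed complement of $H^0(C,L)$. Its radical is then isomorphic to the kernel of the Schur complement $S(\mu)$. This is an $h\times h$ matrix, holomorphic in $\mu$, with
\[
S_{il}(\mu)=-\frac12\int\mu\,(\varphi_i\,\partial\varphi_l-\varphi_l\,\partial\varphi_i)+O(|\mu|^2).
\]
The locus in question is $\{S=0\}$.

For $2\leq l\leq h$, the holomorphic quadratic differentials $\varphi_1\partial\varphi_l-\varphi_l\partial\varphi_1=\varphi_1^2\,d(\varphi_l/\varphi_1)$ are linearly independent. Quadratic differentials form the cotangent space of Teichm\"uller space. So the functions $S_{12},\dots,S_{1h}$ have independent differentials at $\mu=0$, and their common zero set is the required submanifold.
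\end{proof}

\end{document}
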